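\documentclass[12pt]{article}
\usepackage[numbers,sort&compress]{natbib}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}

\title{On the generalized spectral characterization of sparse and inhomogeneous random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is determined by its generalized spectrum (DGS) if its spectrum and that of its complement fix it up to isomorphism. Let $G$ be a random graph on $n$ vertices whose edges appear independently, with possibly different probabilities, all lying in $[\delta,1-\delta]$. We prove that there are absolute constants $C,c>0$ such that
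\begin{equation*}
\Pr(G\text{ is DGS})\ge 1-\exp(-(\delta n)^c)
\end{equation*}
whenever $n$ is large and $\delta n\ge(\log n)^C$. Xiang [arXiv:2610.11047] recently proved that $G(n,1/2)$ is DGS with probability $1-o(1)$, using a symmetry that is available only at density $1/2$. Our result covers $G(n,p)$ for every fixed $p\in(0,1)$ and down to polylogarithmic average degree, which is best possible apart from the power of the logarithm. It also shows that every graph can be made DGS by changing polylogarithmically many edges at each vertex.
\end{abstract}

\section{Introduction}
Let $G$ be a simple graph on $n$ vertices with adjacency matrix $A$. The \emph{generalized spectrum} of $G$ consists of the adjacency spectra of $G$ and of its complement. A nonisomorphic graph with the same generalized spectrum is a \emph{generalized cospectral mate} of $G$, and $G$ is \emph{determined by its generalized spectrum} (DGS) if it has no such mate. Write $e$ for the all-ones vector, and call an orthogonal matrix $Q$ \emph{regular} if $Qe=e$. By a theorem of Johnson and Newman \cite{johnson}, the graphs with the generalized spectrum of $G$ are exactly those whose adjacency matrix equals $Q^\T AQ$ for a regular orthogonal matrix $Q$.

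The graph $G$ is \emph{controllable} if its walk matrix $W=[e,Ae,\ldots,A^{n-1}e]$ is nonsingular. Wang and Xu \cite{wang2006} observed that every such $Q$ is then rational, because $Q^\T W$ is the walk matrix of the integral matrix $Q^\T AQ$. The \emph{level} of $Q$ is the least common denominator of its entries, and $L(G)$ denotes the least common multiple of the levels that occur. If $L(G)=1$ then $G$ is DGS. The following two results are typical of the arithmetic approach to $L(G)$; here $v_p$ is the $p$-adic valuation.

\begin{proposition}[\cite{wang2017}]
If $2^{-\lfloor n/2\rfloor}\det W$ is odd and square-free, then $L(G)=1$.
\end{proposition}

\begin{proposition}[\cite{wlw}]
If $G$ is controllable, $p$ is an odd prime and $W$ has rank $n-1$ modulo $p$, then $v_p(L(G))\le\frac12v_p(\det W)$.
\end{proposition}

Behind such criteria lies the question of whether a typical graph can be recognized from spectral data \cite{vandam}. For the random graph $G(n,p)$ with $p$ fixed, Wang and Zhao \cite{wangzhao} ruled out mates of any fixed level, and Zhao \cite{zhao} ruled out rational orthogonal matrices whose entries have denominators $o((n/\log n)^{1/10})$. However, $\det W$ may have prime factors far beyond this range. All levels have so far been handled only for $p=1/2$.

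\begin{proposition}[Xiang \cite{xiang}]\label{xiang}
The graph $G(n,1/2)$ is DGS with probability $1-o(1)$.
\end{proposition}

The proof of Proposition \ref{xiang} treats large primes by Seidel switching, which replaces $e$ by a random sign vector independent of the matrix. Switching exchanges edges and nonedges across a cut, so it preserves the law of $G(n,p)$ only when $p=1/2$. Some restriction on the density is also necessary for the conclusion.

\begin{proposition}[Van de Berg and Van Werde \cite{vdb}]\label{vdb}
Fix $\varepsilon>0$. If $1+\varepsilon\le np\le\frac1{10}\log n$, then with probability $1-o(1)$ the largest component of $G(n,p)$, and hence the graph itself, has a generalized cospectral mate.
\end{proposition}

We close the gap between Propositions \ref{xiang} and \ref{vdb} up to a power of $\log n$. We also allow every pair of vertices its own edge probability.

\begin{theorem}\label{main}
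There are absolute constants $C,c>0$ such that the following holds for all sufficiently large $n$. Let $(\log n)^C/n\le\delta\le1/2$, and let $G$ be a random graph on $\{1,\ldots,n\}$ in which the edges $ij$ appear independently with probabilities $p_{ij}\in[\delta,1-\delta]$. Then, with probability at least $1-\exp(-(\delta n)^c)$, the graph $G$ is controllable and every regular orthogonal matrix $Q$ with $Q^\T AQ$ integral is a permutation matrix. In particular, $L(G)=1$ and $G$ is DGS.
\end{theorem}

We obtain $c=10^{-7}$ and $C=2\cdot10^7$, with no attempt at optimization. The proof does not use Proposition \ref{xiang}.

The new ingredient is a sieve for large primes that needs no symmetry of the distribution. A prime dividing a level gives a maximal ideal of $\Z[x]$ containing three polynomials attached to $G$. The geometric sieve of Ekedahl \cite{ekedahl,bhargava} would exclude this by eliminating a variable that takes many values, but our variables take only two. Instead, we consider $N$ modifications of the neighborhood of one vertex. By Siegel's lemma we construct a single nonzero polynomial, of degree and logarithmic height roughly $N^{1/3}$, that lies in all the resulting ideals. This confines the ideals to a curve that is known before the last few edges are exposed. A second auxiliary polynomial shows that $N$ modifications produce only about $N^{1/2}$ different ideals on this curve. Two modifications rarely share an ideal of large index, so few of them can have one.

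Several other ingredients are adapted from earlier work. The use of $\Z[x]$-modules follows \cite{lvov,xiang}. Our treatment of small primes is based on the codes and the moment method of Wood \cite{wood}. The greedy construction in Lemma \ref{structure} comes from inverse Littlewood--Offord theory \cite{taovu}.

Section \ref{pre} contains the general tools, including a Schwartz--Zippel inequality for sums of independent vectors. Theorem \ref{main} is proved in Sec.~\ref{pf}. In Sec.~\ref{dis} we draw some consequences and state a conjecture.

\section{Preliminaries}\label{pre}
Throughout, $n$ is sufficiently large and implied constants are absolute. For $\theta\in\mathbb R/\Z$, let $\|\theta\|$ be its distance from $0$, so that $8\|\theta\|^2\le1-\cos2\pi\theta\le20\|\theta\|^2$. A \emph{character} of an abelian group $M$ is a homomorphism $M\to\mathbb R/\Z$. The characters form a compact group $\widehat M$, which we equip with its Haar probability measure. If $b$ is a $(0,1)$-valued random variable with mean in $[\delta,1-\delta]$, then
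\begin{equation}\label{fourier}
|\mathbb E\exp(2\pi\mathrm{i}b\theta)|\le1-\tfrac\delta2(1-\cos2\pi\theta)\le\exp(-4\delta\|\theta\|^2).
\end{equation}

For $a_1,\ldots,a_s\in M$, let $[a_1,\ldots,a_s]$ be the set of all sums $\sum_l\epsilon_la_l$ with $\epsilon_l\in\{0,\pm1\}$. A sequence is \emph{dissociated} if its subset sums are distinct, or equivalently, if no term lies in the bracket of the preceding terms. Taking a maximal dissociated sequence, we see that a group of order at most $2^s$ equals some $[a_1,\ldots,a_s]$.

The \emph{size} of a nonzero $f\in\Z[x]$ is $\sigma(f)=1+\deg f+\log\|f\|_1$, where $\|f\|_1$ is the sum of the absolute values of the coefficients. We put $\sigma(0)=0$. Prime numbers count as irreducible elements of $\Z[x]$.

\begin{lemma}\label{size}
Let $0\ne f\in\Z[x]$. Then $f$ has $O(\sigma(f))$ irreducible factors, and every divisor of $f$ has size $O(\sigma(f))$. If $\pi$ is irreducible and $\pi\nmid f$, then $O(\sigma(\pi)^2\sigma(f))$ prime ideals contain both $\pi$ and $f$.
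\end{lemma}
\begin{proof}
There are at most $\deg f$ nonconstant factors and at most $\log_2\|f\|_1$ constant ones. A divisor $f_1$ satisfies Mignotte's inequality $\|f_1\|_1\le2^{\deg f}\|f\|_1$. If $\pi$ is constant, the prime ideals in question correspond to the irreducible factors of $f$ modulo $\pi$. Otherwise $(\pi,f)$ contains a nonzero integer of absolute value $\exp(O(\sigma(\pi)\sigma(f)))$, namely the resultant, or $f$ itself if $f$ is constant. As $\pi$ is primitive, each prime factor of this integer accounts for at most $\deg\pi$ ideals.
\end{proof}

We use Siegel's lemma in the following form \cite[Sec.~2.9]{bombieri}. A homogeneous linear system in $u$ unknowns, with at most $u/2$ equations and integer coefficients bounded by $B\ge1$, has a nonzero integral solution bounded by $uB$.

\begin{lemma}\label{siegel}
Let $r\in\{2,3\}$ and $r\le d\le\sqrt n$. For $j=1,\ldots,N$, let $\mathfrak a_j$ be the ideal of $\Z[x][Y_1,\ldots,Y_d]$ generated by $Y_1-f_{1j},\ldots,Y_r-f_{rj}$. Suppose that each $f_{ij}$ is a polynomial of degree at most one in $Y_{r+1},\ldots,Y_d$ with coefficients of size at most $n^2$. Put $D=\lceil2dN^{1/r}\rceil$. Then $\bigcap_j\mathfrak a_j$ contains a nonzero polynomial $\Phi$ of degree at most $D$ in $Y$ whose coefficients have size $O(n^2D)$ and have no common irreducible factor in $\Z[x]$.
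\end{lemma}
\begin{proof}
We look for $\Phi$ of degree less than $n^2D$ in $x$, which gives $n^2D\binom{D+d}{d}$ integer unknowns. Membership in $\mathfrak a_j$ means that $\Phi$ vanishes under the substitution $Y_i=f_{ij}$. This imposes at most $2n^2DN\binom{D+d-r}{d-r}$ equations in total, with coefficients $\exp(O(n^2D))$. The ratio of the two binomial coefficients is at least $(D/d)^r\ge4N$, so Siegel's lemma applies. Finally we divide by the greatest common divisor of the coefficients in $\Z[x]$. The substitutions still give zero, and Lemma \ref{size} preserves the bound on the sizes.
\end{proof}

We shall need to know that $\Phi$ does not vanish at a random point. A polynomial $\Lambda$ is \emph{additive} if $\Lambda(X+Y)=\Lambda(X)+\Lambda(Y)$. In characteristic zero this means that $\Lambda$ is a linear form. In characteristic $p$ it means that $\Lambda$ is a linear combination of monomials $X_l^{p^j}$. The next lemma uses stabilizers as in Philippon's zero estimate \cite{philippon}, and decoupling as in \cite{kwan,grebennikov}. What matters for us is its explicit dependence on the degree and the dimension.

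\begin{lemma}\label{sz}
Let $\F$ be an algebraically closed field, let $D\ge1$, and let $\Phi$ be a nonzero polynomial on $\F^d$ of degree at most $D$. Let $S_1,\ldots,S_d$ be independent finitely supported random vectors in $\F^d$. Suppose that $\Pr(\Lambda(S_j)=t)\le\varepsilon$ for all $j$, all $t\in\F$ and all nonzero additive $\Lambda$ of degree at most $D$. Then
\begin{equation*}
\Pr(\Phi(S_1+\cdots+S_d)=0)\le2dD\varepsilon^{1/(d+1)}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\mathcal Z$ be the class of intersections of nonempty families of translates of $\{\Phi=0\}$. Let $f_k$ be the supremum of $\Pr(S_1+\cdots+S_k\in Z)$ over all $Z\in\mathcal Z$ of dimension less than $k$, with $f_0=0$. Put $\theta=D\varepsilon^{1/(d+1)}$. It suffices to show that $f_{k+1}\le f_k+2\theta$ for $k<d$.

Fix $Z\in\mathcal Z$ of dimension at most $k$. Call an irreducible subvariety $Y$ of $\F^d$ \emph{flat} if some nonzero additive polynomial of degree at most $D$ is constant on $Y$. Points are flat. Put $Y^*=\bigcap_{y\in Y}(Z-y)\in\mathcal Z$.

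\smallskip\noindent\textbf{Claim}: If $Y$ is not flat, then $\dim Y^*<k$.

Suppose that $Y^*$ has a component $X$ of dimension $k$. The closure of $X+Y$ is irreducible and lies in $Z$, so it equals $X+y$ for every $y\in Y$. Hence $Y-Y$ lies in the group $\Delta=\{\gamma:X+\gamma=X\}$. This group lies in a translate of $X$, and so in a translate of $\{\Phi=0\}$. Let $\Lambda$ be a nonzero polynomial of least degree vanishing on $\Delta$; its degree is at most $D$. For $\gamma\in\Delta$, the polynomial $\Lambda(u+\gamma)-\Lambda(u)$ has smaller degree and vanishes on $\Delta$, so it is zero. Expand $\Lambda(u+u')$ in monomials in $u'$. The coefficient of each nonconstant monomial is a $\Delta$-invariant polynomial in $u$ of smaller degree, and so is constant by minimality. Since $\Lambda(0)=0$, it follows that $\Lambda$ is additive. It is constant on $Y$, which proves the Claim.

\smallskip
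Let $T=S_1+\cdots+S_k$, and let $T_1,\ldots,T_d$ be independent copies of $T$. Start with the list consisting of $\F^d$ and modify it $d$ times. At step $j$, keep the flat members and discard the other members $Y$ with $T_j\in Y^*$. For each remaining $Y$, choose a translate of $\{\Phi=0\}$ that contains $Z-T_j$ but not $Y$, and replace $Y$ by the components of its intersection with this translate. The final list consists of flat varieties, and by B\'ezout's inequality it has at most $D^d$ members. Their union therefore has measure at most $D^d\varepsilon$ under the law of $S_{k+1}$.

Call $y$ \emph{heavy} if $\Pr(T\in Z-y)\ge f_k+\theta$. Suppose that a heavy $y$ lies in a nonflat member $Y$ before step $j$. By the Claim, $T_j\in(Z-y)\setminus Y^*$ with probability at least $\theta$, and then $y$ is still covered after that step. So the final list covers $y$ with probability at least $\theta^d$. It follows that $\Pr(S_{k+1}\text{ is heavy})\le(D/\theta)^d\varepsilon\le\theta$, and hence $\Pr(T+S_{k+1}\in Z)\le f_k+2\theta$.
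\end{proof}

Finally, let $M=\bigoplus_a\Z/d_a\Z$ be a finite abelian group with coordinates $t_a$. A function $q\colon M\to\mathbb R/\Z$ is \emph{quadratic} if $q(u+v)-q(u)-q(v)$ is biadditive. The quadratic functions are generated by
\begin{equation}\label{quad}
\frac{t_a}{d_a},\qquad\frac{t_a(t_a-d_a)}{2d_a},\qquad\frac{t_at_b}{\gcd(d_a,d_b)}\quad(a<b).
\end{equation}
Indeed, the first kind generates the characters, and the forms attached to the other two kinds generate all symmetric biadditive forms. Put $\Pi=\prod_{a<b}\gcd(d_a,d_b)$. Then there are $|M|^2\Pi$ quadratic functions. There are $|M[2]|\,\Pi$ \emph{skew forms}, that is, biadditive maps $\beta\colon M\times M\to\mathbb R/\Z$ with $\beta(u,v)=-\beta(v,u)$. Here $M[2]$ is the $2$-torsion subgroup. We call $z\in M^n$ \emph{isotropic} if $\sum_iq(z_i)=0$ for every quadratic function $q$. This property passes to quotients of $M$, and it implies $\sum_iz_i=0$.

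\section{Proof of Theorem \ref{main}}\label{pf}
We first describe the arithmetic trace left by a mate. Put
\begin{equation*}
\chi=\det(xI-A),\qquad\psi=e^\T\adj(xI-A)e,\qquad\varphi=\tfrac12(x\psi-n\chi).
\end{equation*}
We have $2\varphi=e^\T A\adj(xI-A)e$, and $\adj(xI-A)$ is a polynomial in $A$ over $\Z[x]$. For every integral vector $u$, the number $u^\T Au$ is even and $u^\T u\equiv e^\T u\pmod2$. By induction $e^\T A^je$ is even for all $j\ge1$, and so $\varphi\in\Z[x]$.

Let $Q$ be a rational regular orthogonal matrix with $Q^\T AQ$ integral. The lattices $\Gamma=\Z^n$ and $\Gamma'=Q\Z^n$ are self-dual and $A$-invariant, and both contain $e$. Let $\Gamma_0=\Gamma\cap\Gamma'$, and regard $M_Q=\Gamma/\Gamma_0$ as a finite $\Z[x]$-module on which $x$ acts as $A$. Let $z_Q\in M_Q^n$ list the images of the standard basis vectors $e_i$. Then $Az_Q=xz_Q$. The inclusion $\chi,\psi\in\m^2$ in the next proof also appears in the local theory of \cite{xiang}.

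\begin{lemma}\label{local}
The vector $z_Q$ is isotropic. Let $\m$ be a maximal ideal of $\Z[x]$ with $\m M_Q\ne M_Q$. Then $\m$ contains $\chi$, $\chi'$, $\psi$ and $\varphi$, and there is a nonzero vector $z$ over $\Z[x]/\m$ with $Az=xz$ and $e^\T z=0$.
\end{lemma}
\begin{proof}
The inner product induces a perfect pairing of $\Gamma/\Gamma_0$ with $\Gamma'/\Gamma_0$. So the character $t_a/d_a$ of $M_Q$ is given by a vector $y_a\in\Gamma'$. The sums of the functions \eqref{quad} over the entries of $z_Q$ are
\begin{equation*}
e^\T y_a,\qquad\tfrac12d_a(y_a^\T y_a-e^\T y_a),\qquad\frac{d_ad_b}{\gcd(d_a,d_b)}\,y_a^\T y_b.
\end{equation*}
These are integers, since $Q^\T y_a$ is integral and $Q^\T e=e$. Thus $z_Q$ is isotropic. Its image under a surjection $M_Q\to\Z[x]/\m$ is the required vector $z$.

Let $S$ be $A$ or $A-ee^\T$, with characteristic polynomial $\chi_S=\chi$ or $\chi+\psi$. Let $x$ act on $\Gamma$ and $\Gamma'$ as $S$. The action on $\Gamma/\Gamma_0$ and $\Gamma'/\Gamma_0$ does not depend on this choice. By duality these two modules have the same annihilator, so both have nonzero localizations at $\m$. In particular, $\chi_S\in\m$.

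Suppose that $\chi_S\notin\m^2$. Then $\mathcal O=\Z[x]_\m/(\chi_S)$ is a discrete valuation ring. Also $xI-S$ has corank one modulo $\m$, so $\Gamma_\m$ is cyclic. The $\mathcal O$-module $(\Gamma+\Gamma')_\m$ has no $\Z$-torsion and contains $\Gamma_\m$ with finite index, so it is free of rank one. Its submodules $\Gamma_\m$ and $\Gamma'_\m$ are therefore nested, and one of the two localizations above vanishes. This contradiction gives $\chi,\psi\in\m^2$. Hence $\chi'\in\m$ and $2\varphi\in\m^2$. Since $\m^2$ is $\m$-primary and $2\notin\m^2$, we get $\varphi\in\m$.
\end{proof}

From now on, $G$ is the random graph of Theorem \ref{main}, with $c=10^{-7}$ and $C=2\cdot10^7$. Put
\begin{equation*}
\kappa=\lfloor(\delta n)^c\rfloor\ge\log n.
\end{equation*}
An event is \emph{negligible} if, for every fixed $a$, its probability is at most $2^{-a\kappa}$ for large $n$. All our estimates are uniform, so a union of $n^{O(1)}$ such events is negligible. An integer $s$ is \emph{admissible} if $\kappa\le s\le\kappa^{200000}$; then $\log n\le s$ and $s^{50}\le\delta n$.

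The next three lemmas show that vectors resembling eigenvectors of $A$ have no additive structure, unless they take their values in a small finite module.

\begin{lemma}\label{sparse}
Outside a negligible event, the following holds. Let $M$ be an abelian group, let $t\in M$, and let $z\in M^n$ have exactly $m$ nonzero entries, where $1\le m\le n/\kappa^2$. Then at least $\frac1{30}\min(n,\delta nm)$ entries of $Az$ differ from $t$.
\end{lemma}
\begin{proof}
Let $X$ be the support of $z$. By averaging, there is a character $\xi$ with $\sum_{j\in X}(1-\cos2\pi\xi(z_j))\ge m$. Round $\xi(z_j)$ and $\xi(t)$ to multiples $\theta_j$ and $\theta$ of $n^{-3}$. Then $\sum_{j\in X}(1-\cos2\pi\theta_j)\ge2m/3$, and $(Az)_i=t$ implies
\begin{equation}\label{near}
\Bigl\|\sum_{j\in X}A_{ij}\theta_j-\theta\Bigr\|\le n^{-2}.
\end{equation}
There are at most $n^{7m}$ choices for $X$ and the rounded values. Fix one. The events \eqref{near} for $i\notin X$ are independent. By Eq.~\eqref{fourier}, the probability $\rho$ of any one of them satisfies $2\rho-1-20n^{-4}\le\exp(-\delta m/3)$, so $1-\rho\ge\frac1{10}\min(1,\delta m)$. By Chernoff's inequality, the probability that fewer than $\frac1{30}\min(n,\delta nm)$ of them fail is $\exp(-\Omega(\min(n,\delta nm)))$. Since $m\log n=o(\min(n,\delta nm))$, the union bound completes the proof.
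\end{proof}

\begin{lemma}\label{structure}
Outside a negligible event, the following holds for every admissible $s$. Let $M$ be a $\Z[x]$-module, let $z\in M^n$ and $t,a_1,\ldots,a_s\in M$, and let $K$ be a set of at most $2n/s^4$ indices. Suppose that
\begin{equation}\label{eig}
z_i\in[a_1,\ldots,a_s]\quad\text{and}\quad(Az)_i=xz_i+t\qquad\text{for all }i\notin K.
\end{equation}
Then $M$ has a submodule $M_0$ of order at most $4^{s\kappa}$ that contains all but at most $3n/s^4$ entries of $z$, and such that
\begin{equation}\label{codeineq}
\sum_{j:\,z_j\in M_0}\|\xi(z_j)\|^2\ge n/s^5\qquad\text{for all }0\ne\xi\in\widehat{M_0}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\tau=1/100$ and $\nu=s^4/n\le\delta/2$. We attach to each solution of \eqref{eig} a \emph{record}, consisting of three parts and taking $\exp(o(n))$ values. We then show that a counterexample with a given record exists with probability $\exp(-\Omega(n))$.

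The first part consists of $K$ and the \emph{type}, by which we mean the set of integer relations among the $2s+1$ elements $a_l,xa_l,t$ with coefficients bounded by $10n$. The type is determined by the lattice it generates. By Hadamard's inequality, a maximal independent set of these relations generates a sublattice of index $n^{O(s)}$. So $O(s\log n)$ of them generate the whole lattice, and there are $\exp(O(s^2\log^2n))$ types. All the equations considered below are relations of this kind. We may therefore check them in one fixed realization of each type.

Let $P$ be the set of integer combinations of $a_l,xa_l,t$ with coefficients bounded by $n$. By Eq.~\eqref{eig}, the element $b_i=\sum_{j\in K}A_{ij}z_j$ lies in $P$ for $i\notin K$. For $y\ne0$, a random character satisfies $\|\xi(y)\|\ge1/4$ with probability at least $1/3$. Hence there are $O(s\log n)$ characters such that any two elements of $P$ are at distance at least $1/4$ under one of them. The second part of the record lists their values at $a_l,xa_l,t$ and at $z_j$ for $j\in K$, rounded to multiples of $n^{-3}$. There are $\exp(O(n/s))$ possibilities. As $b_i$ is the only element of $P$ that approximately matches these values, \emph{the record and the columns of $A$ indexed by $K$ determine all the $b_i$}.

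For a set $U$ disjoint from $K$, let $\mu_U$ be the law of $\sum_{j\in U}\epsilon_jz_j$. Here the $\epsilon_j$ are independent, equal to each of $\pm1$ with probability $\nu/2$, and zero otherwise. The Fourier transform
\begin{equation*}
\widehat\mu_U(\xi)=\prod_{j\in U}\bigl(1-\nu(1-\cos2\pi\xi(z_j))\bigr)
\end{equation*}
is nonnegative, so $\mu_U(0)=\max\mu_U\ge(2n+1)^{-s}$. For fixed values $z_j$ and $i\notin U$, Eq.~\eqref{fourier} gives
\begin{equation}\label{atom}
\max_y\Pr\Bigl(\sum_{j\in U}A_{ij}z_j=y\Bigr)\le\mu_U(0).
\end{equation}
Starting from $U=\emptyset$, keep adding an index $i\notin K\cup U$ with $\mu_U(z_i)<(1-\tau)\mu_U(0)$ as long as one exists. Each step multiplies $\mu_U(0)$ by at most $1-\nu\tau$, so the process stops with $|U|=O(n/s^2)$. The third part of the record consists of $U$ and the $z_j$ for $j\in U$. It has $\exp(O(n/s))$ possible values.

Write $\mu=\mu_U$, $\rho=\mu(0)$ and $X=\{y:\mu(y)\ge(1-\tau)\rho\}$. These are determined by the record, and $z_i\in X$ for all $i\notin K\cup U$.

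\smallskip\noindent\emph{Case 1}: $\mu(X)<1-2\tau$. Then $|X|\rho\le1-\tau$. Fix the values $z_i\in X$ for $i\notin K\cup U$, and expose all edges except those between $U$ and these indices. The equations \eqref{eig} for these indices are now independent, and each has probability at most $\rho$ by Eq.~\eqref{atom}. So a solution exists with probability at most $(|X|\rho)^{n-o(n)}=\exp(-\Omega(n))$.

\smallskip\noindent\emph{Case 2}: $\mu(X)\ge1-2\tau$. Put $M_0=X+X=X-X$. We have $\rho-\mu(y)=\int\widehat\mu(\xi)(1-\cos2\pi\xi(y))\,d\xi$, and $1-\cos(u+v)\le2(1-\cos u)+2(1-\cos v)$. Hence $\mu\ge(1-4\tau)\rho$ on $M_0$, and
\begin{equation*}
\frac{1-2\tau}\rho\le|X|\le|M_0|\le\frac1{(1-4\tau)\rho}<\frac32|X|.
\end{equation*}
Freiman's classical argument now shows that $M_0$ is a group. Indeed, for $y\in M_0$ the set $X+y$ covers more than half of $X$. Any two such translates meet, so $M_0-M_0\subseteq X-X$. Moreover, $|M_0|\le4^{s\kappa}$, and $\mu$ is within $6\tau$ of the uniform measure on $M_0$ in total variation.

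Let $U^-=\{j\in U:z_j\notin M_0\}$ and $U^+=U\setminus U^-$. We claim that $\nu|U^-|<5\tau$. Otherwise, among $\lceil5\tau/\nu\rceil$ indices of $U^-$, exactly one has $\epsilon_j\ne0$ with probability at least $5\tau(1-5\tau)>2\tau$. By the formula for the Fourier transform, adding further indices cannot increase the mass of $M_0$. This contradicts $\mu(M_0)\ge1-2\tau$.

So at most $3n/s^4$ entries lie outside $M_0$. Also $\mu_{U^+}(0)\le\rho/(1-5\tau)$, and $\mu_{U^+}$ is within $11\tau$ of the uniform measure on $M_0$. For $0\ne\xi\in\widehat{M_0}$ we obtain
\begin{equation*}
\tfrac12\ge\widehat\mu_{U^+}(\xi)\ge1-20\nu\sum_{j\in U^+}\|\xi(z_j)\|^2,
\end{equation*}
which gives Eq.~\eqref{codeineq}.

It remains to exclude the records with $xM_0\not\subseteq M_0$. Expose the columns indexed by $K\cup U^-$. For $i\notin K\cup U$, Eq.~\eqref{eig} then determines $xz_i$ modulo $M_0$, which leaves at most $|M_0|/2$ choices for $z_i\in M_0$. Since $\frac12|M_0|\mu_{U^+}(0)<0.6$, the argument of Case 1 with $U^+$ in place of $U$ bounds the probability of a solution by $0.6^{n-o(n)}$.
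\end{proof}

\begin{definition}\normalfont
A vector $z\in M^n$ is an \emph{$s$-code} if $\sum_j\|\xi(z_j)\|^2\ge n/s^5$ for every nonzero character $\xi$ of $M$. It is \emph{$s$-spread} if, for all $a_1,\ldots,a_s\in M$, more than $n/s^{20}$ of its entries lie outside $[a_1,\ldots,a_s]$.
\end{definition}

\begin{lemma}\label{spread}
Assume the conclusions of Lemmas \ref{sparse} and \ref{structure}, and let $s$ and $s^5$ be admissible. Let $\F$ be a field, and let $V\subseteq\F^n$ be spanned by $e$ and the vectors $e_i$, $i\in K$, where $|K|\le s$.

\textup{(i)} Let $M$ be a $\Z[x]$-module of order at most $2^s$. If the entries of $z\in M^n$ generate $M$ and $Az=xz$, then $z$ is an $s$-code.

\textup{(ii)} Let $\lambda\in\F$ generate a subring with more than $4^{s\kappa}$ elements. If $z\ne0$ and $(\lambda I-A)z\in V$, then $z$ is $s$-spread.

\textup{(iii)} Let $\F$ have characteristic $p$, where $0<p\le2^s$. Let $f\in\F[T]$ be monic of degree $d\le s$, with no root algebraic over $\F_p$. If $f(A)z=\sum_{j<d}A^jc_j$, where the $c_j\in V$ are not all zero, then $z$ is $s$-spread.
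\end{lemma}
\begin{proof}
(i) Take $M_0$ from Lemma \ref{structure}. Modulo $M_0$, the vector $z$ has at most $3n/s^4$ nonzero entries, and $Az=xz$ vanishes wherever $z$ does. By Lemma \ref{sparse}, $z$ vanishes modulo $M_0$. So $M_0=M$.

(ii) Suppose not, and apply Lemma \ref{structure} to $M=\F$ with $x$ acting as $\lambda$. A nonzero submodule has more than $4^{s\kappa}$ elements, so $M_0=0$. Thus $z$ has $m$ nonzero entries with $1\le m\le3n/s^4$. But $Az$ is constant outside $m+s$ coordinates, contrary to Lemma \ref{sparse}.

(iii) Suppose that $X=\{i:z_i\notin[a_1,\ldots,a_s]\}$ has at most $n/s^{20}$ elements. Write $f=\sum_jf_jT^j$. Let $E\subseteq\F$ be the $\F_p$-span of the elements $f_ja_l$ and the entries of the $c_j$, so that $1\le\dim E\le3s^2$. By averaging, there is an $\F_p$-linear projection $\pr\colon\F\to E$ with $\pr(z_i)\ne0$ for at least half of the $i\in X$. Applying $\pr$ entrywise, put
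\begin{equation*}
Y(T)=\sum_{j\le d}T^j\pr(f_jz)-\sum_{j<d}T^jc_j.
\end{equation*}
As $\pr$ commutes with $A$, substituting $A$ for $T$ gives zero. Therefore $Y=(TI-A)Z$, where the entries of $Z$ are polynomials of degree less than $d$ with coefficients in $E$. The coefficient of $T^{d-1}$ in $Z$ is $\pr(z)$.

Regard $Z$ as a vector over $M=\F[T]/(f)$, with $x$ acting as $T$. Its entries lie in a group of order at most $2^{s^5}$. For $i\notin X$, the first sum in $Y_i$ equals $z_if(T)$. So $Y$ is constant modulo $f$ outside $X\cup K$, and Lemma \ref{structure} applies with parameter $s^5$. Every nonzero element of $\F_p[T]$ is invertible modulo $f$, so $M$ has no nonzero finite submodule. Hence $Z$ has $m\le3n/s^{20}$ nonzero entries, and $|X|\le2m$ by the choice of $\pr$. Now $AZ$ is constant outside $3m+s$ coordinates, and Lemma \ref{sparse} forces $m=0$. Then $X=\emptyset$, $z=\pr(z)=0$ and $Y=0$. So all the $c_j$ vanish, a contradiction.
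\end{proof}

We can now deal with modules of moderate order.

\begin{lemma}\label{equi}
Let $s$ be admissible, let $M$ be an abelian group of order at most $2^s$, and let $z\in M^n$ be a fixed $s$-code. Then $\Pr(Az=y)\le2|M[2]|\,\Pi\,|M|^{-n}$ for every $y\in M^n$.
\end{lemma}
\begin{proof}
For $\xi=(\xi_1,\ldots,\xi_n)\in\widehat M^n$, put $E_i=\sum_{j\ne i}\|\xi_i(z_j)+\xi_j(z_i)\|^2$ and $E=\sum_iE_i$. Fourier inversion and Eq.~\eqref{fourier} give $\Pr(Az=y)\le|M|^{-n}\sum_\xi\exp(-2\delta E)$.

\smallskip\noindent\textbf{Claim}: There is a skew form $\beta$ such that $\xi_i=\beta(z_i,\cdot)$ for all but at most $s^{25}E/n$ indices $i$.

We may assume that $E<n^2/s^{25}$. Put $\varepsilon=s^{-5}$. The set $X=\{i:E_i\le n/s^{20}\}$ misses at most $\varepsilon n$ indices, so every nonzero character $\zeta$ satisfies
\begin{equation}\label{sep}
\sum_{j\in X}\|\zeta(z_j)\|^2\ge3\varepsilon n/4.
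\end{equation}
Consider the random walk on $M$ that stays put with probability $1/2$ and otherwise moves by a uniformly chosen $\pm z_j$, $j\in X$. Its nontrivial Fourier coefficients lie in $[0,1-3\varepsilon]$, and $(1-3\varepsilon)^{s^6}<1/|M|$. So every $u\in M$ is a sum of at most $s^6$ terms $\pm z_i$ with $i\in X$. Let $\beta(u,\cdot)$ be the corresponding sum of the characters $\pm\xi_i$. The triangle inequality gives
\begin{equation}\label{close}
\Bigl(\sum_{j\in X}\|\beta(u,z_j)+\xi_j(u)\|^2\Bigr)^{1/2}\le s^6(n/s^{20}+1)^{1/2}\le\tfrac1{10}\sqrt{\varepsilon n}.
\end{equation}
By Eq.~\eqref{sep}, only one character satisfies the last bound in \eqref{close}. In particular, $\beta(z_i,\cdot)=\xi_i$ for $i\in X$. Next apply Eq.~\eqref{sep} to the characters $\beta(u+v,\cdot)-\beta(u,\cdot)-\beta(v,\cdot)$, and then to $\beta(u,\cdot)+\beta(\cdot,u)$. By Eq.~\eqref{close} they vanish, so $\beta$ is a skew form. If $\zeta=\xi_i-\beta(z_i,\cdot)$ is nonzero, then $i\notin X$ and $\xi_i(z_j)+\xi_j(z_i)=\zeta(z_j)$ for all $j\in X$. Hence $E_i\ge3\varepsilon n/4$, and the Claim follows.

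\smallskip
By the Claim, $\sum_\xi\exp(-2\delta E)\le|M[2]|\,\Pi\,\bigl(1+2^s\exp(-2\delta n/s^{25})\bigr)^n\le2|M[2]|\,\Pi$.
\end{proof}

\begin{lemma}\label{moderate}
Outside a negligible event, $\Z^n$ has no $A$-invariant sublattice of index between $2^{\kappa^6}$ and $2^{2\kappa^6}$ such that the images of $e_1,\ldots,e_n$ in the quotient form an isotropic vector.
\end{lemma}
\begin{proof}
Let $s=2\kappa^6$. By Lemma \ref{spread}(i), it suffices to count the sublattices for which this vector is an $s$-code. Fix an abelian group $M$ whose order $m$ lies in the given range.

For a nonzero quadratic function $q$, the mean of $\exp(2\pi\mathrm{i}q)$ over $M$ has modulus at most $2^{-1/2}$. Indeed, it is zero if $q$ is a character, and in general its squared modulus is at most the density of the radical of the attached form. There are $m^2\Pi\le2^{n/2}$ quadratic functions. By orthogonality, at most $2m^n/(m^2\Pi)$ vectors in $M^n$ are isotropic.

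A sublattice with quotient isomorphic to $M$ gives $|\Aut M|$ vectors $z\in M^n$, each satisfying $Az=xz$ for some $x\in\End M$. By Lemma \ref{equi}, the expected number of these sublattices is at most
\begin{equation*}
\frac{|\End M|}{|\Aut M|}\cdot\frac{4|M[2]|}{m^2}.
\end{equation*}
Modulo its radical, $\End M$ is a product of matrix rings over prime fields, with at most $\sqrt{2v_p(m)}$ factors for each $p$. At least a quarter of each factor is invertible, so the first ratio is $m^{o(1)}$. The number of abelian groups of order $m$ is also $m^{o(1)}$. The total expectation is therefore at most
\begin{equation*}
\sum_{m\ge2^{\kappa^6}}2^{v_2(m)}m^{-7/4}\le2^{-\kappa^6/2}\sum_{m\ge1}2^{v_2(m)}m^{-5/4}=O(2^{-\kappa^6/2}).\qedhere
\end{equation*}
\end{proof}

We turn to the sieve. A nonzero prime ideal $\q$ of $\Z[x]$ is \emph{large} if $\Z[x]/\q$ has more than $2^{\kappa^6}$ elements, possibly infinitely many. A large prime is an \emph{obstruction at the vertex $i$} if, over the fraction field of $\Z[x]/\q$, there is a vector $z$ with $Az=xz$, $e^\T z=0$ and $z_i\ne0$. We treat $i=n$, as the other vertices are handled in the same way. Write
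\begin{equation*}
A=\begin{bmatrix}A_0&v\\v^\T&0\end{bmatrix},\quad g=\det(xI-A_0),\quad R=(xI-A_0)^{-1},\quad w=gRe,\quad h=e^\T w.
\end{equation*}
Lemmas \ref{sparse}, \ref{structure} and \ref{spread} hold for $A_0$ with the same proofs. The last entry of $\adj(xI-A)e$ is
\begin{equation*}
\alpha(v)=g+w^\T v.
\end{equation*}
An obstruction contains both $\chi$ and $\alpha$, because modulo it every row of $\adj(xI-A)$ is a multiple of $z^\T$.

We regard $\chi,\chi',\psi,\varphi$ as functions of $v$. Taking a Schur complement gives $\chi=g(x-v^\T Rv)$ and $g\psi=h\chi+\alpha^2$. So each $P\in\{\chi,\chi',\psi,\varphi\}$ has a symmetric matrix $B_P$ with
\begin{equation}\label{polar}
P(v+u)=P(v)+u^\T B_Pv+P(u)-P(0).
\end{equation}
Explicitly, $B_\chi=-2gR$, $B_{\chi'}=-2g'R+2gR^2$, $gB_\psi=hB_\chi+2ww^\T$ and $2B_\varphi=xB_\psi-nB_\chi$. As $g$ is monic, $B_\psi$ is divisible by $2$. Thus all four matrices have entries in $\Z[x]$, of size $O(n\log n)$. We shall use the identities
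\begin{equation}\label{gamma}
(xI-A_0)w=ge,\qquad(xI-A_0)B_P\in\gamma_PI+\Z[x]\,ew^\T\quad(P=\chi,\psi,\varphi),
\end{equation}
where $\gamma_\chi=-2g$, $\gamma_\psi=-2h$ and $\gamma_\varphi=ng-xh$. Note that $\gamma_\varphi$ is monic.

Next we set aside some fair coins in $v$. Declare each coordinate \emph{free} independently with probability $2\delta$. A free coordinate is a fair coin, and any other coordinate $v_j$ equals $1$ with probability $(p_{jn}-\delta)/(1-2\delta)$. This gives $v$ the right law. Put
\begin{equation*}
k_2=\kappa^{100},\qquad k_1=k_2^{80},\qquad k_0=k_1^{80}.
\end{equation*}
Outside a negligible event there are at least $k_0$ free coordinates. Choose a uniformly random sequence of $k_0$ distinct free coordinates, and let $K_2\subset K_1\subset K_0$ be its initial segments of lengths $k_2,k_1,k_0$. By symmetry the sequence is uniform among all sequences of distinct indices, and it is independent of $A_0$. Given everything else, the restriction of $v$ to $K_0$ is uniform.

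For $i\in\{1,2\}$, write $k=k_i$ and $s=k^3$. At fixed positions of the sequence inside $K_{i-1}\setminus K_i$, reserve disjoint blocks $J_1,J_2$ of size $k$ and $U_1,\ldots,U_{2k+4}$ of size $s^{25}$. Let $K^+=K_i\cup J_1\cup J_2$, and let $V$ be the span of $e$ and the $e_j$, $j\in K^+$. The \emph{test vectors of stage $i$} are of two kinds:

(a) the nonzero vectors $tw+B_Pu$ over an algebraic closure of the fraction field of $\Z[x]/(\pi)$, where $\pi$ is irreducible, $P\in\{\chi,\psi,\varphi\}$, $t$ is a scalar and $u$ is supported on $K^+$;

(b) the vectors $\sum_{j=0}^{5k}\bigl(R(x^{p^j})c_j+R(x^{p^j})^2c_j'\bigr)$ over $\overline{\F_p(x)}$, where $p\le2^s$ is a prime and the $c_j,c_j'\in V$ are not all zero.

\begin{lemma}\label{hit}
Outside a negligible event depending only on $A_0$ and the chosen sequence, the following statements hold.

\textup{(i)} For $i=1,2$, every test vector of stage $i$ has $k_i^3$ dissociated entries in each block $U_j$ of that stage.

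\textup{(ii)} For every large prime $\q$ with $w\not\equiv0\pmod\q$, the reduction of $w$ modulo $\q$ has $\kappa^4$ dissociated entries in $K_2$.
\end{lemma}
\begin{proof}
Let $s=k_i^3$ in (i) and $s=\kappa^4$ in (ii). Fix an $A_0$ for which Lemma \ref{spread} applies; in (i), fix $K^+$ as well. All the vectors in question are $s$-spread. For $w$ and for kind (a), this follows from Eq.~\eqref{gamma} and Lemma \ref{spread}(ii). For kind (b), use Lemma \ref{spread}(iii) with $f=\prod_j(T-x^{p^j})^2$. Its hypothesis holds because the polynomials $f/(T-x^{p^j})$ and $f/(T-x^{p^j})^2$ are linearly independent.

Let $z$ be a fixed $s$-spread vector, and let $U$ be a random set of $s^{25}$ indices avoiding at most $s$ given ones. Draw $U$ in $s$ rounds of $s^{24}$ indices. In each round, look for an entry outside the bracket of those selected in earlier rounds. Every draw succeeds with probability at least $s^{-20}/2$, so
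\begin{equation}\label{single}
\Pr(z\text{ has no }s\text{ dissociated entries in }U)\le\exp(-s^4/3).
\end{equation}

Let $\mathcal R$ be the set of $(0,\pm1)$-vectors with at most $s$ nonzero entries, so that $|\mathcal R|=\exp(O(s^2))$. The event in \eqref{single} depends only on the \emph{pattern} $\{u\in\mathcal R:u^\T z=0\}$. It suffices to show that $\exp(O(s^3))$ patterns occur.

Over each field, and for each $P$, our vectors lie in the column space of a matrix $Y$ with at most $s$ columns. A pattern consists of all $u\in\mathcal R$ for which $u^\T Y$ lies in the span of at most $s$ selected vectors of this form. There are $\exp(O(s^3))$ selections. This settles kind (b), which involves at most $2^s$ fields.

In the other cases, $Y$ is the reduction of a fixed matrix over $\Z[x]$ modulo a prime ideal. Consider the matrix over $\Z[x]$ with rows $u^\T Y$, $u\in\mathcal R$. The pattern is determined by the selection and by which minors of this matrix lie in the prime ideal. By Lemma \ref{size}, the nonzero minors have $\exp(O(s^3))$ irreducible factors in total, and two nonassociated factors lie in $n^{O(1)}$ common prime ideals. A prime ideal contains none, one, or at least two of these factors. So there are $\exp(O(s^3))$ possibilities in all.
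\end{proof}

In the next two lemmas, we fix $A_0$ and a sequence satisfying Lemma \ref{hit}. The first constructs the auxiliary polynomial.

\begin{lemma}\label{aux}
Let $i\in\{1,2\}$ and $k=k_i$. Fix $v$ outside $K_{i-1}$, and let $v^\circ$ be obtained from $v$ by setting the coordinates in $K_i$ to zero. Let $u_1,\ldots,u_N$ be fixed $(0,1)$-vectors supported on $K_i$, where $N\le2^k$. Suppose that one of the following holds:

\textup{(i)} $r=2$, $\mathcal P=\{P\}$ with $P\in\{\chi,\psi,\varphi\}$, and $\pi$ is irreducible with $\pi\nmid\gamma_P$;

\textup{(ii)} $r=3$, $\mathcal P=\{\chi,\chi'\}$ and $\pi=3$.

\noindent Then, with probability at least $1-2^{1-k/4}$, there is $\Psi\in\Z[x]$ with $\pi\nmid\Psi$ and $\sigma(\Psi)\le n^3N^{1/r}$ that lies, for every $j$, in the ideal generated by $\alpha(v^\circ+u_j)$ and the $P(v^\circ+u_j)$, $P\in\mathcal P$.
\end{lemma}
\begin{proof}
Consider the $d=r+(r-1)k$ variables $Y_\alpha$, $Y_P$ and $Y_{P,l}$, where $P\in\mathcal P$ and $l\in K_i$. Let $y$ be the point with corresponding coordinates $\alpha(v^\circ)$, $P(v^\circ)$ and $(B_Pv^\circ)_l$. Let $\mathfrak a_j$ be generated by
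\begin{equation*}
Y_\alpha+w^\T u_j\qquad\text{and}\qquad Y_P+\sum_{l\in K_i}(u_j)_lY_{P,l}+P(u_j)-P(0)\quad(P\in\mathcal P).
\end{equation*}
By Eq.~\eqref{polar}, these generators take the values $\alpha(v^\circ+u_j)$ and $P(v^\circ+u_j)$ at $y$. Take $\Phi$ and $D\le2^k$ from Lemma \ref{siegel}, and put $\Psi=\Phi(y)$. Then $\Psi$ lies in the required ideals and has size $O(n^2D)\le n^3N^{1/r}$.

Let $\F$ be an algebraic closure of the fraction field of $\Z[x]/(\pi)$. The polynomial $\Phi$ is nonzero over $\F$, and it does not depend on $v^\circ$. We must bound the probability $\varepsilon$ that $\Phi(y)=0$ in $\F$.

We first remove the variables $Y_P$, whose values are quadratic in $v^\circ$, by decoupling as in \cite{ctv}. Fix $P_1\in\mathcal P$. Let $y(u)$ be the value of $y$ when the coordinates in $J_1$ are set to $u$. By the Cauchy--Schwarz inequality, there are $u\ne u'$ such that
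\begin{equation*}
\Pr\bigl(\Phi(y(u))=\Phi(y(u'))=0\bigr)\ge\varepsilon^2-2^{-k}.
\end{equation*}
In passing from $y(u)$ to $y(u')$, the coordinates $Y_\alpha$ and $Y_{P,l}$ change by constants. The coordinate $Y_P$ changes by an affine function $b_P$ of the remaining coins, with coefficient vector $B_P(u'-u)$. Treat the $b_P$ as new variables, and form the resultant of $\Phi$ and its shifted copy with respect to $Y_{P_1}$. If $\Phi$ does not involve $Y_{P_1}$, keep $\Phi$ instead. The resultant is a nonzero polynomial, because the roots of the second polynomial are shifted by the indeterminate $b_{P_1}$. It has degree at most $2D^2$, and its value is zero with probability at least $\varepsilon^2-2^{-k}$. If $r=3$, repeat this step with $J_2$ and the other element of $\mathcal P$.

We arrive at a nonzero polynomial $\Theta$, of degree at most $8D^4\le2^{5k}$, in $d'\le2k+4$ affine functions of the remaining coins. Let $Y$ be the $(n-1)\times d'$ matrix whose columns are their coefficient vectors. These columns are $w$ and vectors $B_Pu$, where for each $P$ the vectors $u$ are linearly independent and supported on $K^+$.

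\smallskip\noindent\textbf{Claim}: Applying a nonzero additive polynomial $\Lambda$ of degree at most $2^{5k}$ to the rows of $Y$ gives a test vector of stage $i$.

If the characteristic is zero or exceeds $2^{5k}$, then $r=2$ and $\Lambda$ is linear. We obtain a vector $tw+B_Pu$ with $(t,u)\ne0$. If $u\ne0$, this vector is nonzero by Eq.~\eqref{gamma}, since $\gamma_Pu$ is not a multiple of $e$. If $u=0$, it is nonzero because $w=0$ would imply $g=h=0$ and so $\gamma_P=0$. Thus it is of kind (a).

Otherwise $\F=\overline{\F_p(x)}$ with $p\le2^{5k}$. By Eq.~\eqref{gamma} and the formula for $B_{\chi'}$, each column of $Y$ is $Rc+R^2c'$ for an explicit pair $(c,c')\in V\times V$. These pairs are linearly independent, since $g$ and $\gamma_P$ are nonzero in case (i), and $2g$ is nonzero in case (ii). Raising all entries to the power $p^j$ preserves this independence and replaces $R(x)$ by $R(x^{p^j})$. So we obtain a vector of kind (b), which proves the Claim.

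\smallskip
Fix all coins outside $U_1,\ldots,U_{d'}$, and let $S_j$ be the sum of the rows $l\in U_j$ of $Y$ with $v_l=1$. By the Claim and Lemma \ref{hit}(i), $\Lambda(S_j)$ takes each value with probability at most $2^{-k^3}$. By Lemma \ref{sz}, the value of $\Theta$ is zero with probability at most
\begin{equation*}
(4k+8)\,2^{5k}\,2^{-k^3/(2k+5)}\le2^{-k}.
\end{equation*}
Going back through the one or two decoupling steps gives $\varepsilon\le2^{1-k/4}$.
\end{proof}

\begin{lemma}\label{curve}
Fix $v$ outside $K_1$. Let $P\in\{\chi,\psi,\varphi\}$, and let $\pi$ be irreducible with $\pi\nmid\gamma_P$. Let $\mathcal S$ be a set of large primes, modulo each of which $w\ne0$. Suppose that every $\Psi\in\Z[x]$ with $\pi\nmid\Psi$ lies in at most $2^{\kappa^2}\sigma(\Psi)$ members of $\mathcal S$. Then
\begin{equation*}
\Pr\bigl(\alpha(v),P(v)\in\q\text{ for some }\q\in\mathcal S\bigr)\le2^{-\kappa^3/3}.
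\end{equation*}
\end{lemma}
\begin{proof}
Call $v$ \emph{bad} if such a prime exists, and choose one such prime $\q(v)$ for each bad $v$. Let $N=2^{\kappa^3}$, and let $u_1,\ldots,u_N$ be independent uniform $(0,1)$-vectors supported on $K_2$. Put $v^{(j)}=v^\circ+u_j$, with $v^\circ$ as in Lemma \ref{aux} for $i=2$. Each $v^{(j)}$ has the law of $v$.

Suppose that $v^{(j)}$ is bad and $j'\ne j$. By Lemma \ref{hit}(ii), the conditional probability that $\alpha(v^{(j')})\in\q(v^{(j)})$, given $v^{(j)}$, is at most $2^{-\kappa^4}$. So, except with probability $N^22^{-\kappa^4}+2^{1-k_2/4}$, the primes chosen for the bad $v^{(j)}$ are distinct and all contain the polynomial $\Psi$ of Lemma \ref{aux}. In that case at most $2^{\kappa^2}n^3N^{1/2}$ of the $v^{(j)}$ are bad. Taking expectations, we obtain
\begin{equation*}
\Pr(v\text{ is bad})\le2^{\kappa^2}n^3N^{-1/2}+N^22^{-\kappa^4}+2^{1-k_2/4}\le2^{-\kappa^3/3}.\qedhere
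\end{equation*}
\end{proof}

Part (i) of the next lemma was proved for $G(n,1/2)$ by O'Rourke and Touri \cite{orourke}, with a different error bound and by other methods.

\begin{lemma}\label{large}
Outside a negligible event,

\textup{(i)} $G$ is controllable, and

\textup{(ii)} no maximal ideal containing $\chi$, $\chi'$, $\psi$ and $\varphi$ is an obstruction at any vertex.
\end{lemma}
\begin{proof}
By the union bound, it suffices to consider obstructions at the vertex $n$.

\smallskip\noindent\textbf{Claim 1}: Let $\q$ be a large prime, chosen as a function of $A_0$, with $w\equiv0\pmod\q$. Then the event that $\q$ is an obstruction is negligible.

We have $g\in\q$ by Eq.~\eqref{gamma}. So there is a nonzero vector $y$ with $A_0y=xy$ over the fraction field of $\Z[x]/\q$. By Lemma \ref{spread}(ii) and Eq.~\eqref{single}, outside a negligible event $y$ has $\kappa^4$ dissociated entries in $K_2$. Then $y^\T v=0$ has probability at most $2^{-\kappa^4}$. On the other hand, if $z=(z',z_n)$ witnesses an obstruction, then $(xI-A_0)z'=z_nv$, which forces $y^\T v=0$. This proves Claim 1.

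\smallskip
If $G$ is not controllable, then $A$ has an eigenvector orthogonal to $e$. Hence a prime ideal generated by a nonconstant irreducible polynomial is an obstruction at some vertex. Those with $w\equiv0$ contain $g$, so there are fewer than $n$ of them, and Claim 1 applies. The others are excluded by Lemmas \ref{size} and \ref{curve}, with $P=\chi$ and $\pi=3$. This proves (i).

The same argument applies to the graph with adjacency matrix $A_0$, so we may assume that this graph is controllable. Then $h/g=e^\T Re$ has $n-1$ distinct poles, and $g$ and $h$ are coprime. A maximal ideal with $w\equiv0$ contains both $g$ and $h$. By Lemma \ref{size} there are $n^{O(1)}$ such ideals, and Claim 1 excludes them.

To treat the other maximal ideals, put $N=2^{\kappa^2}$ and $S=n^3N^{1/3}$. Let $v^\circ$ be as in Lemma \ref{aux} for $i=1$, and write $\mathfrak b(v)=(\alpha(v),\chi(v),\chi'(v))$. Given $v^\circ$, call a nonzero $\Psi$ of size at most $S$ \emph{reliable} if $\Psi\in\mathfrak b(v^\circ+u)$ for all but a fraction $N^{-1/4}$ of the $(0,1)$-vectors $u$ supported on $K_1$.

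\smallskip\noindent\textbf{Claim 2}: Outside a negligible event, there is a reliable polynomial.

We use the counting argument known as Occam's razor \cite{occam}. Choose $N$ such vectors $u_j$ independently and uniformly. By Lemma \ref{aux}(ii), outside a negligible event some nonzero $\Psi$ of size at most $S$ lies in every $\mathfrak b(v^\circ+u_j)$. There are $\exp(O(S^2))$ polynomials of size at most $S$. Given $v^\circ$, an unreliable one lies in all $N$ ideals with probability at most $\exp(-N^{3/4})$. Since $S^2=n^6N^{2/3}=o(N^{3/4})$, Claim 2 follows.

\smallskip
Now fix $v$ outside $K_1$, and fix a reliable $\Psi$. Except with probability $N^{-1/4}$ we have $\Psi\in\mathfrak b(v)$. In that case every obstruction as in (ii) contains one of the $O(S)$ irreducible factors $\pi$ of $\Psi$.

For each such $\pi$ there is $P$ with $\pi\nmid\gamma_P$. If $\pi$ is constant, take $P=\varphi$. Otherwise $\pi$ does not divide both $g$ and $h$, and we take $P=\chi$ or $P=\psi$. Let $\mathcal S$ consist of the large maximal ideals that contain $\pi$ and modulo which $w\ne0$. We have $\sigma(\pi)^2=O(S^2)=o(2^{\kappa^2})$, so Lemma \ref{size} verifies the hypothesis of Lemma \ref{curve}. Summing over $\pi$ gives a probability $O(S2^{-\kappa^3/3})$, which is negligible.
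\end{proof}

We can now assemble the proof.

\begin{proof}[Proof of Theorem \ref{main}]
A negligible event has probability at most $\exp(-(\delta n)^c)$ for large $n$. We may therefore assume the conclusions of Lemmas \ref{sparse}, \ref{structure}, \ref{moderate} and \ref{large}. Let $Q$ be a regular orthogonal matrix with $Q^\T AQ$ integral. As $G$ is controllable, $Q$ is rational.

Every composition factor of $M_Q$ has the form $\Z[x]/\m$ with $\m M_Q\ne M_Q$. By Lemmas \ref{local} and \ref{large}(ii), no such $\m$ is large. So all composition factors have order at most $2^{\kappa^6}$. If $|M_Q|>2^{2\kappa^6}$, then $M_Q$ has a quotient module of order between $2^{\kappa^6}$ and $2^{2\kappa^6}$. The image of $z_Q$ in this quotient is isotropic, contrary to Lemma \ref{moderate}.

Thus $|M_Q|\le2^s$ with $s=2\kappa^6$, and $z_Q$ is an $s$-code by Lemma \ref{spread}(i). A column $y$ of $Q$ defines a character of $M_Q$ that sends the $j$-th entry of $z_Q$ to $y_j$ modulo $1$. Since
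\begin{equation*}
\sum_j\|y_j\|^2\le y^\T y=1<n/s^5,
\end{equation*}
this character is zero, and $y$ is integral. So $Q$ is an integral regular orthogonal matrix, that is, a permutation matrix. By the theorem of Johnson and Newman, $G$ is DGS.
\end{proof}

\section{Applications and future work}\label{dis}
We keep the constants $C$ and $c$ of Sec.~\ref{pf}, for which $cC=2$. Equal edge probabilities give the following result.

\begin{theorem}\label{gnp}
If $n\min(p,1-p)\ge(\log n)^C$, then $G(n,p)$ is DGS with probability $1-o(1)$. If $n(\log n)^C\le m\le\binom n2-n(\log n)^C$, then almost all labeled graphs with $n$ vertices and $m$ edges are DGS.
\end{theorem}
\begin{proof}
The first statement is a special case of Theorem \ref{main}, with failure probability at most $\exp(-(\log n)^2)$. For the second, take $p=m/\binom n2$. Then $m$ is the most likely number of edges of $G(n,p)$, so it occurs with probability at least $n^{-2}$. Conditioning on it gives the result.
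\end{proof}

By Proposition \ref{vdb}, the exponent $C$ cannot be replaced by a number less than $1$. For fixed $p$, including $p=1/2$, Theorem \ref{main} bounds the failure probability by $\exp(-n^{\Omega(1)})$. The same bound holds for stochastic block models whose edge probabilities stay away from $0$ and $1$.

Unequal edge probabilities also yield a statement about all graphs.

\begin{theorem}\label{edit}
Let $n$ be sufficiently large. Every graph on $n$ vertices can be turned into a DGS graph by adding or deleting at most $2(\log n)^C$ edges at each vertex.
\end{theorem}
\begin{proof}
Change the status of each pair of vertices independently with probability $\delta=(\log n)^C/n$. All edge probabilities are then $\delta$ or $1-\delta$, so the new graph is DGS with probability $1-o(1)$. By Chernoff's inequality, with probability $1-o(1)$ no vertex meets more than $2\delta n$ changed pairs.
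\end{proof}

The total number of changes in Theorem \ref{edit} is optimal up to the logarithmic factor.

\smallskip\noindent\textbf{Example 1}. The graph on $10$ vertices in \cite[Example 1]{wlw} is not DGS. Let $G$ be the disjoint union of $n/10$ copies of it. Fewer than $n/20$ changes leave one copy untouched, and replacing that copy by one of its mates gives a mate of the whole graph. So at least $n/20$ changes are needed to make $G$ DGS.

\smallskip
Our argument does not settle Haemers' conjecture that almost all graphs are determined by the adjacency spectrum alone. In that problem the orthogonal matrix need not be rational or fix $e$, so Lemma \ref{local} is not available. For the generalized spectrum, the next task is to find the exact threshold in Theorem \ref{gnp}. We expect that the density needed for connectivity already suffices.

\begin{conjecture}
Fix $\varepsilon>0$. If $(1+\varepsilon)(\log n)/n\le p\le1/2$, then $G(n,p)$ is DGS with probability $1-o(1)$.
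\end{conjecture}

\end{document}
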